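\documentclass[reqno]{amsart}
\usepackage[a4paper,hmarginratio=1:1]{geometry}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\numberwithin{equation}{section}

\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\gr}{gr}
\newcommand{\pic}{\mathrm{pic}}
\newcommand{\gl}{\mathrm{gl}}
\newcommand{\alg}{\mathrm{alg}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
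\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\Fl}{\mathrm{Fl}}

\title{The comparison map for Hopkins' Picard group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every invertible Morava module is realized by an invertible $K(n)$-local spectrum, settling the case $n=p=2$ left open by Barthel--Schlank--Stapleton--Weinstein. The resulting extension of the algebraic Picard group by the exotic one splits exactly when $p$ is odd. We deduce that the $K(2)$-local Picard group at the prime $2$ is $\Z_2^2\oplus\Z/3\oplus\Z/16\oplus\Z/8\oplus\Z/4\oplus(\Z/2)^3$. We also construct exotic invertible spectra at all heights $1+\sqrt{2p-2}\le n\le p-2$. Hence the known range in which the Picard group is algebraic is optimal up to one height.
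\end{abstract}

\maketitle

\section{Introduction}

\subsection{Results}
Let $\Pic_{n,p}$ be the group of invertible $K(n)$-local spectra at a prime $p$. Hopkins, Mahowald and Sadofsky \cite{HMS} compared it with the group of invertible Morava modules through an exact sequence
\begin{equation}\label{eq:seq}
0\to\kappa_{n,p}\to\Pic_{n,p}\xrightarrow{\ \varepsilon\ }\Pic^{\alg}_{n,p}.
\end{equation}
The elements of $\kappa_{n,p}$ are called exotic. Barthel, Schlank, Stapleton and Weinstein \cite{BSSW} determined the last term. For $n\ge2$ it is
\begin{equation}\label{eq:bssw}
\Pic^{\alg}_{n,p}\cong\cZ_{n,p}\oplus\Z_p\oplus(\Z/2)^{e},\qquad \cZ_{n,p}=\lim_k\Z/p^k(2p^n-2),
\end{equation}
where $e=0$ for odd $p$, $e=2$ for $p=2<n$, and $e=3$ for $p=n=2$. They also showed that $\varepsilon$ is surjective when $(n,p)\ne(2,2)$. Whether the third copy of $\Z/2$ is realized was left open \cite{BSSW,BBGHPS}; Henn had studied this question in unpublished work. Our first result removes the exception and decides when $\varepsilon$ has a section.

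\begin{thmx}\label{thmA}
For every height $n\ge1$ and every prime $p$, the map $\varepsilon$ is surjective. It is split surjective if and only if $p$ is odd.
\end{thmx}

The splitting for odd $p$ follows formally from \cite{BSSW}. For $p=2$, the obstruction is the exotic element $Q=J(2\sigma-2)$ of Beaudry--Bobkova--Goerss--Henn--Pham--Stojanoska \cite{BBGHPS}. It was known to be nonzero for $n=2$ and, using \cite{HLS}, for odd $n$. Its nonvanishing at all heights is proposed as a conjecture in \cite[\S1]{BBGHPS}. Theorem~\ref{thm:Q} proves the stronger statement that $Q\notin2\kappa_{n,2}$.

The main theorem of \cite{BBGHPS} is that $\kappa_{2,2}\cong(\Z/8)^2\oplus(\Z/2)^3$. Our realization of the missing class is precise enough to solve the extension problem, and so we obtain the last unknown Picard group at heights $n\le 2$.

\begin{thmx}\label{thmB}
There is an isomorphism
\[
\Pic_{2,2}\cong\Z_2^{2}\oplus\Z/3\oplus\Z/16\oplus\Z/8\oplus\Z/4\oplus(\Z/2)^{3}.
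\]
\end{thmx}

There remains the question of when $\varepsilon$ is injective, that is, when \eqref{eq:bssw} computes $\Pic_{n,p}$ itself. For $p\ge5$, injectivity holds if $n\le\sqrt{2p-2}$ \cite{HMS}. It fails for $p=2$ \cite{HLS} and for $n=p-1$ \cite{BGHS}. As far as we know, no nonzero exotic element had been found at a height not divisible by $p-1$. We show that such elements appear almost as soon as the classical bound allows.

\begin{thmx}\label{thmC}
Let $2\le n\le p-2$, and let $r$ be the number of partitions of $2p-2$ into distinct odd parts of size at most $2n-3$. Then $\kappa_{n,p}$ surjects onto $(\Z/p)^r$. In particular,
\[
\kappa_{n,p}\ne0\qquad\text{whenever}\qquad 1+\sqrt{2p-2}\le n\le p-2.
\]
\end{thmx}

Thus for $p\ge5$, the first height $n_p$ at which $\varepsilon$ is not an isomorphism satisfies
\[
\sqrt{2p-2}<n_p\le\lceil\sqrt{2p-2}\,\rceil+1.
\]
(For $p=5$ the upper bound is the case $n=p-1$ of \cite{BGHS}.) This determines $n_p$ when $2p-2$ is a square; for example, $n_{19}=7$.

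We do not decide injectivity in all cases. For each odd $p$, Theorem~\ref{thmC} leaves open the heights $n\ge p$ and at most one further height, the one with $(n-1)^2<2p-2<n^2$. The latter includes the case $n^2=2p-1$ studied in \cite{CZ}. The recent preprint \cite{OAI} proves a finiteness theorem for stabilizer cohomology which implies that $\kappa_{n,p}$ is finite. We make no use of it.

\subsection{Main ideas of the proof}
The missing Morava module $M$ is a square root of the discriminant of the $2$-torsion of the universal deformation. There are infinitely many obstructions to realizing it, and we treat them in three steps.

The first obstruction is a trace, so it depends only on the class of $M$ in a Grothendieck group. There $M$ is a combination of the Morava modules of $BA_4$, $BC_2$ and a point, so this obstruction vanishes. Next we restrict to a $5$-arithmetic subgroup $\Gamma$ of the stabilizer group. It acts on a contractible $2$-complex with finite stabilizers, and $M$ can be realized one cell at a time. Finally, modulo the central element $-1$, the group $\Gamma$ has the same cohomology as the stabilizer group in high degrees. This leaves a single obstruction group, which vanishes by a theorem of Miller--Ravenel--Wilson. The group $\Gamma$ and its complex are those behind Behrens' spectrum $Q(5)$ \cite{Beh,BO}. The comparison in high degrees is modelled on Henn's centralizer resolution \cite{Hen19}.

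The results on exotic elements have a common source. The $J$-homomorphism turns a $K$-theory class on the stabilizer group, with leading term $x$ of degree $2p-2$, into an exotic element detected by $\alpha_1x$. We show that suitable products $\alpha_1x$ are already nonzero on the first-order neighbourhood of the closed point of Lubin--Tate space modulo $p$. For odd $p$ we do this by extending to twisted coefficients the method of Dotto--Le Hung \cite{DL}, which relates stabilizer cohomology to the flag variety.

\section{The $K(n)$-local Picard group}

This section sets up descent and the $J$-homomorphism. It then reduces Theorems~\ref{thmA} and~\ref{thmB} to two statements, proved in Sections~\ref{sec:Q} and~\ref{sec:M}.

\subsection{Descent}
Put $\F=\F_{p^n}$ and $q=2p-2$. Let $E$ be Morava $E$-theory over $\F$, with homotopy groups $E_t$. Write $A=E_0=W(\F)[[u_1,\dots,u_{n-1}]]$, with maximal ideal $\m$, and $\omega=E_2$. The stabilizer group is
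\[
\G=G\rtimes\Gal(\F/\F_p),\qquad G=\OO_D^*=S\rtimes\F^*,
\]
where $D$ is the division algebra of invariant $1/n$ over $\Q_p$ and $S$ is the group of principal units. The reduced norm, extended trivially over the Galois group, gives $\det\colon\G\to\Z_p^*$. The paper \cite{BSSW} works over $\overline{\F}_p$, which gives the same invertible Morava modules by Galois descent. We identify an even Morava module with its part in degree zero, and we write Picard groups additively.

We use the descent method of Mathew--Stojanoska \cite{MS} in the profinite form due to Mor \cite{Mor}. A \emph{sheaf} is a hypercomplete sheaf on the site of profinite $\G$-sets. For a sheaf of spectra $\cF$ and a closed subgroup $H$, we write $\cF^{hH}=\cF(\G/H)$. Postnikov towers converge, and the sheaf cohomology of a profinite module is its continuous cohomology.

By \cite{Mor}, there is a sheaf $\cE$ of $\mathbb{E}_\infty$-rings with $\cE(\G)=E$ and homotopy sheaves $E_t$, such that $\Pic_{n,p}=\pi_0\pic(\cE)^{h\G}$. Put
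\[
\cL=\tau_{\ge1}\pic(\cE)=\Sigma\gl_1\cE,\qquad \pi_1\cL=A^*,\qquad \pi_{t+1}\cL=E_t\quad(t\ge1).
\]
Then $\pi_0\cL^{h\G}$ is the even part of $\Pic_{n,p}$, and on it $\varepsilon$ is the truncation map to $H^1(\G,A^*)$.

We have $(A^*)^{\G}=\Z_p^*$ \cite[Lemma 1.33]{BG}, and these units lift to the local sphere. The central subgroup $\mu_{p-1}$ forces $H^*(\G,E_t)=0$ for $0<t<q$. Therefore $\kappa_{n,p}=\pi_0(\tau_{\ge q+1}\cL)^{h\G}$, and truncation defines a homomorphism
\[
\phi\colon\kappa_{n,p}\to H^{q+1}(\G,E_q).
\]
Its target is killed by $p$, as the action of the central element $1+p$ shows.

\subsection{The $J$-homomorphism}
Let $\alpha_1\in H^1(\G,E_q)$ be the class of $g\mapsto(gv_1-v_1)/p$. It detects a generator of $\pi_{q-1}\Sph_{(p)}$. Let $\cK$ be the $p$-completion of the constant sheaf $\tau_{\ge q}ku$. The sheaf $\tau_{\ge q}\cL=\tau_{\ge q+1}\cL$ is $p$-complete, so the $J$-homomorphism $ku\to ko\to\pic(\Sph)$ induces a map $J\colon\cK\to\tau_{\ge q+1}\cL$.

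\begin{lem}\label{lem:J}
If $\xi\in\pi_0\cK^{h\G}$ has leading term $x\in H^q(\G,\Z_p)$, then $\phi(J\xi)=\alpha_1x$, up to a unit independent of $\xi$.
\end{lem}

\begin{proof}
The truncation $\tau_{\le q+1}J$ is a map $\Sigma^q\Z_p\to\Sigma^{q+1}E_q$. Such a map is the connecting map of an extension of abelian sheaves. By $p$-completeness, $\Ext^1(\Z_p,E_q)=\Ext^1(\Z,E_q)$, so the map acts as cup product with a class in $H^1(\G,E_q)$. To identify the class, evaluate on a generator of $\pi_qku$. The $J$-homomorphism sends it to a generator of $\pi_{q-1}\Sph_{(p)}$. Since $\Omega^{\infty+2}\cL\simeq\Omega^{\infty+1}\cE$, the class is a unit multiple of $\alpha_1$.
\end{proof}

Now let $p=2$. Let $\chi$ and $\psi$ be the quadratic characters of $\G$ obtained by composing $\det$ with the nontrivial quadratic characters of the first and second factors of $\Z_2^*=\{\pm1\}\times(1+4\Z_2)$. Let $\sigma$ be the real sign representation. Pulling back $\sigma-1$ and applying $ko\to\pic(\Sph)$ gives classes
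\[
J_\chi,\ J_\psi\in\Pic_{n,2}.
\]
Their Morava modules are the twists $A(\chi)$ and $A(\psi)$; compare \cite{BBGHPS,CSY}. By \cite{BSSW}, these modules generate a copy of $(\Z/2)^2$ in $\Pic^{\alg}_{n,2}$.

We have $2J_\psi=0$. Indeed, $2J_\psi$ is pulled back from a section of the constant sheaf $\tau_{\ge2}\pic(\Sph)$ for the group $1+4\Z_2$, and this group has cohomological dimension one. We put $Q=2J_\chi\in\kappa_{n,2}$.

\subsection{The first-order neighbourhood}\label{ssec:first}
For $j\in\Z/n$, let $\lambda_j$ be the character $a\mapsto a^{p^j}$ of $\F^*$. We write characters additively. By \cite{DH}, the $G$-module $V=E_{-2}/(p,\m^2)$ is the Dieudonn\'e module modulo $p$. Concretely, $\OO_D\otimes_{\Z_p}W(\F)$ is the ring of $n\times n$ matrices that are upper triangular modulo $p$, and $V=\F^n$ is its standard module. The basis vector $e_j$ has weight $\lambda_j$.

Modulo $(p,\m^2)$, the $p$th power of a generator of $\omega$ spans a $G$-stable line of weight $-\lambda_1$. Hence
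\[
V':=E_q/(p,\m^2)\cong V(-\lambda_1).
\]
Here $e_1$ corresponds to $v_1$, and $e_n$ spans the quotient $E_q/\m$. Let $h\in H^1(G,V')$ be the image of $\alpha_1$. Its further image in $H^1(G,E_q/\m)$ is the nonzero class $h_{1,0}$ of \cite[\S6.3]{Rav}.

\subsection{A reduction of Theorems~\ref{thmA} and~\ref{thmB}}

\begin{thm}\label{thm:Q}
For $p=2$ and every $n\ge1$, we have $\phi(Q)\ne0$. In particular $Q\notin2\kappa_{n,2}$.
\end{thm}

For $n=p=2$, let $G_{48}\subset\G$ be the finite subgroup attached to the supersingular elliptic curve; see \S\ref{ssec:finite}.

\begin{thm}\label{thm:X}
There is a class $X\in\Pic_{2,2}$ with the following properties.
\begin{enumerate}
\item The modules $\varepsilon(X)$, $A(\chi)$ and $A(\psi)$ form a basis of the $2$-torsion of $\Pic^{\alg}_{2,2}$.
\item The image of $X$ in $\Pic(E^{hG_{48}})$ is $\Sigma^{12}E^{hG_{48}}$.
\end{enumerate}
\end{thm}

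\begin{proof}[Proof of Theorems~\ref{thmA} and~\ref{thmB}, assuming Theorems~\ref{thm:Q} and~\ref{thm:X}]
Surjectivity follows from \cite{HMS,BSSW} and Theorem~\ref{thm:X}(1).

The group $\Pic_{n,p}$ is an extension of a finite cyclic group by an abelian pro-$p$ group containing $\kappa_{n,p}$ \cite[Proposition 14.3]{HS}. So $\varepsilon$ is an isomorphism on prime-to-$p$ parts, and a surjection of $\Z_p$-modules on pro-$p$ parts. It therefore has a section over the summand $\cZ_{n,p}\oplus\Z_p$ of \eqref{eq:bssw}, or over $\cZ_{1,p}$ if $n=1$. For odd $p$ this summand is the whole group.

For $p=2$, every lift of $A(\chi)$ has the form $J_\chi+a$ with $a\in\kappa_{n,2}$. Its double is $Q+2a$, which is nonzero by Theorem~\ref{thm:Q}. Hence $\varepsilon$ has no section.

Now let $n=p=2$, and let $\Theta$ be the preimage of $(\Z/2)^3$, so that $\Pic_{2,2}\cong\Z_2^2\oplus\Z/3\oplus\Theta$. From \cite{BBGHPS} we use that $\kappa_{2,2}\cong(\Z/8)^2\oplus(\Z/2)^3$ and that $2Q=0$. As $Q$ is not divisible by $2$, it spans a direct summand of $\kappa_{2,2}$.

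The suspension has order exactly $192$ in $\Pic(E^{hG_{48}})$ \cite{Bau,BG}. By Theorem~\ref{thm:X}(2), the element $2X\in\kappa_{2,2}$ thus has order $8$. So does its projection to a complement of $\langle Q\rangle$. An element of maximal order spans a direct summand, and we conclude that
\[
\kappa_{2,2}=\langle Q\rangle\oplus\langle2X\rangle\oplus\kappa',\qquad\kappa'\cong\Z/8\oplus(\Z/2)^2.
\]
Hence $\Theta=\langle J_\chi\rangle\oplus\langle X\rangle\oplus\kappa'\oplus\langle J_\psi\rangle$, where $J_\chi$, $X$ and $J_\psi$ have orders $4$, $16$ and $2$.
\end{proof}

For $n\ge3$, the same argument describes the extension as
\[
\Pic_{n,2}\cong\cZ_{n,2}\oplus\Z_2\oplus\Z/2\oplus\frac{\kappa_{n,2}\oplus\Z}{\langle(Q,-2)\rangle}.
\]

\section{The extension class at the prime $2$}\label{sec:Q}

In this section $p=2$, and we prove Theorem~\ref{thm:Q}. We regard $\chi$ as a class in $H^1(G,\F_2)$.

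\begin{lem}\label{lem:chi}
The class $v_1\chi^2\in H^2(G,V')$ is nonzero.
\end{lem}

\begin{proof}
The abelianization of the kernel of the reduced norm has odd order \cite{Rie}. So every continuous homomorphism $G\to\Z/4$ factors through $\Z_2^*$, and $\chi$ does not lift to $\Z/4$. Thus $\chi^2\ne0$ in $H^2(G,\F)$. This settles the case $n=1$, where $V'=\F v_1$.

For $n\ge2$, it suffices to show that $H^1(G,V')\to H^1(G,V'/\F v_1)$ is surjective. The composition factors of $V'/\F v_1$ are the nontrivial characters $\lambda_j-\lambda_1$ with $2\le j\le n$. For a character $\mu$, the dimension of $H^1(G,\F(\mu))$ is the multiplicity of $\mu$ in $H_1(S,\F)$. By \cite[Theorem 6.3.12]{Rav}, the nontrivial characters occurring there are the $\lambda_k-\lambda_{k+1}$, each once.

The equality $\lambda_j-\lambda_1=\lambda_k-\lambda_{k+1}$ says that $2^j+2^k\equiv2\pmod{2^n-1}$. This forces $j\equiv k\equiv0\pmod n$. So $H^1(G,V'/\F v_1)$ has dimension at most one, and by \S\ref{ssec:first} it is spanned by the image of $h$.
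\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Q}]
The virtual representation $2\sigma-2$ underlies $\sigma\otimes\mathbb{C}-1$, whose first Chern class reduces to $\chi^2$. By Lemma~\ref{lem:J}, the image of $\phi(Q)$ in $H^3(G,V')$ is $h\chi^2$.

The central element $-1$ acts trivially on $V'$. So the multiplication $G\times\{\pm1\}\to G$ induces a map
\[
H^*(G,V')\to H^*(G,V')[w],\qquad|w|=1.
\]
Since $-1$ acts on $E_2$ by $-1$, the cocycle defining $\alpha_1$ shows that $h\mapsto h+v_1w$. Also $\chi^2\mapsto\chi^2+nw^2$. The coefficient of $w$ in the image of $h\chi^2$ is therefore $v_1\chi^2$, which is nonzero by Lemma~\ref{lem:chi}.
\end{proof}

\section{The anomalous Morava module}\label{sec:M}

The goal of this section is Theorem~\ref{thm:X}, so $n=p=2$ throughout. A bar over a group denotes its quotient by the central subgroup $C_2=\{\pm1\}$.

\subsection{Finite subgroups and invariants}\label{ssec:finite}
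We build $E$ from the curve $y^2+y=x^3$. Its endomorphism ring over $\F_4$ is the Hurwitz order $\OO$, with the usual quaternion units $i,j$, and its Frobenius has square $-2$. Thus
\[
\G=D^*/(-2)^{\Z},\qquad G_{48}=\OO[1/2]^*/(-2)^{\Z},\qquad G_{24}=G_{48}\cap G=\OO^*=Q_8\rtimes C_3.
\]
The element $1+i$ generates a subgroup $C_8\subset G_{48}$, which meets $G$ in $C_4=\langle i\rangle$. We use three known facts.

\begin{enumerate}
\item[(F1)] One can choose $u_1$ so that $\bar G_{24}$ acts on $A/2=\F_4[[z^{-1}]]$, where $z=u_1^{-1}$, as the group of all substitutions $z\mapsto az+b$ with $a\in\F_4^*$ and $b\in\F_4$. This is the reduction of Strickland's formulas \cite[\S2]{Bea}.
\item[(F2)] The groups $\pi_tE^{hC_2}$ for $t=0,1,2$ are $A$, $H^1(C_2,E_2)=\omega/2$ and $H^2(C_2,E_4)=\omega^2/2$. Every $\pi_tE^{hC_2}$ is a finitely generated $A$-module \cite{HahnShi}.
\item[(F3)] The map $\pi_0E^{hC_4}\to A^{C_4}$ is an isomorphism \cite{BO,BBHS}. By Galois descent, the same holds for $C_8$.
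\end{enumerate}

\begin{lem}\label{lem:finite}
\leavevmode
\begin{enumerate}
\item For $F=\bar G_{48}$ and $F=\bar C_8$, we have $H^1(F,\omega/2)=H^2(F,\omega/2)=0$.
\item Every element of $(\omega/2)^{\bar C_8}$ is a norm.
\item The class $v_1\in\omega/2=H^3(C_2,\omega)$ is not restricted from $H^3(Q_8,\omega)$.
\end{enumerate}
\end{lem}

\begin{proof}
Division by the invariant element $v_1$ gives an isomorphism of $\bar G_{24}$-modules
\[
\omega/2\cong z\F_4[[z^{-1}]]=\langle1,z\rangle\oplus z^{-1}\F_4[[z^{-1}]].
\]
The second summand is also a summand of the field $\F_4((z^{-1}))$, with complement $\F_4[z]$. So it is cohomologically trivial, by the normal basis theorem.

The summand $\langle1,z\rangle$ is free over $\F_4[\bar C_4]$. For $\bar Q_8=\F_4$, write $H^*(\bar Q_8,\F_4)=\F_4[s,s']$, where $s$ is the identity of $\F_4$ and $s'$ is its conjugate. The module $\langle1,z\rangle$ is the extension with class $s$, so its cohomology is $\F_4[s']$. The group $C_3$ acts nontrivially on $s'$ and on $s'^2$. Galois descent now gives (1) and (2).

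By the periodicity of the cohomology of $Q_8$, the restriction in (3) is the restriction on Tate cohomology $\hat H^{-1}$. This is induced by the norm of $\bar Q_8$ on $\omega/2$. The norm vanishes on $\langle1,z\rangle$, so its image lies in the second summand and misses $v_1$.
\end{proof}

\begin{lem}\label{lem:inv}
The coinvariants $(\omega^2/2)_G$ vanish, and $(\omega/2)^{\G}=\F_2v_1$.
\end{lem}

\begin{proof}
By \cite[\S5]{MRW} and Morava's change of rings theorem, $H^0(G,E_*/(2,v_1^\infty))$ has an $\F_4$-basis consisting of the $v_1^{-b}$ with $b\ge1$ and of classes $x_k^s/v_1^b$ with $s$ odd and $1\le b\le a_k$. Here $x_k$ has degree $6\cdot2^k$, while $a_0=1$, $a_1=2$ and $a_k=3\cdot2^{k-1}$ for $k\ge2$. As $a_k<3\cdot2^k$, none of these classes has degree zero. Hence
\begin{equation}\label{eq:mrw}
\bigl(\F_4((u_1))/\F_4[[u_1]]\bigr)^G=0.
\end{equation}

The Kodaira--Spencer isomorphism $\omega^2\cong\Omega^1_{A/W(\F_4)}$ is equivariant up to a twist by the determinant \cite{GH}, and that twist is trivial modulo $2$. The residue pairing thus identifies the continuous dual of $\omega^2/2$ with $\F_4((u_1))/\F_4[[u_1]]$. This proves the first claim.

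If $\F_4((u_1))^G$ contained a nonconstant element, it would contain one with a pole, contrary to \eqref{eq:mrw}. Dividing by $v_1$, we obtain the second claim.
\end{proof}

\subsection{The module $M$ and the first obstruction}
Let $K_0$ be the Grothendieck group of finitely generated $A$-modules with a continuous semilinear $\G$-action.

\begin{prop}\label{prop:M}
There is an invertible Morava module $M$ such that:
\begin{enumerate}
\item $[M]=[E^0BA_4]-[E^0BC_2]-[A]$ in $K_0$, where $A_4$ is the alternating group;
\item $M\otimes\omega^6$ has a $G_{48}$-invariant generator;
\item $M$, $A(\chi)$ and $A(\psi)$ form a basis of the $2$-torsion of $\Pic^{\alg}_{2,2}$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $H$ be the universal deformation. The ring $R=E^0BC_2=A[[x]]/[2](x)$ is the ring of functions on $H[2]$, and it is free on $1,x,x^2,x^3$. We have $E^0BA_4=(R\otimes_AR)^{C_3}$, where $C_3$ permutes the Euler classes $x_1,x_2,x_3$ of the nontrivial characters of $C_2\times C_2$. The restriction $\rho\colon E^0BA_4\to R$ sends $(x_1,x_2,x_3)$ to $(x,x,0)$.

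We claim that the image of $\rho$ is $A\oplus x^2R$. If $I$ is the augmentation ideal of $R\otimes_AR$, then $I/I^2$ has no nonzero $C_3$-invariants. This gives one inclusion. For the other, $x^2R$ is generated over $A$ by $x^2$, $x^4$ and $x^3$. These are the images of $x_1x_2+x_2x_3+x_3x_1$, of its square, and of $x_1^2x_2+x_2^2x_3+x_3^2x_1$. Since $xR/x^2R=\omega/2$, we get an exact sequence
\[
0\to K\to E^0BA_4\xrightarrow{\rho}E^0BC_2\to\omega/2\to0.
\]

Over $A[1/2]$, the scheme $H[2]^2$ is finite \'etale. It is the disjoint union of the origin, of three copies of $H[2]\setminus0$ permuted by $C_3$, and of the scheme of bases of $H[2]$. So $K[1/2]$ is the module of functions on the double cover that parametrizes bases modulo $C_3$. Its even part is $A[1/2]$.

Let $M\subset K$ be the submodule of odd functions. It is the kernel of a map from a finite free module to a torsion-free one. So it is reflexive of rank one, and hence free. The quotient $K/M$ is a finitely generated submodule of $A[1/2]$ which spans it. It therefore equals $2^aI'$ for some $a\in\Z$ and some ideal $I'$ of finite colength.

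In $K_0$ we have $[\omega^k/2]=0$, and thus $[\omega^k/\m]=[\omega^k/2]-[\omega^{k-1}/2]=0$. The modules $\omega^k/\m$ are all the simple objects, so $[K/M]=[A]$. This proves (1).

Since $A[1/2]^*=2^{\Z}\times A^*$, an invertible module has an invariant generator as soon as it has one after inverting $2$. In particular $M^{\otimes2}\cong A$. By Serre--Tate theory, $H[2]$ is the $2$-torsion of an elliptic curve over $A$ with an action of $G_{48}$. Let $\xi_1,\xi_2,\xi_3$ be the Weierstrass $x$-coordinates of its points of order two. Then $\prod_{a<b}(\xi_a-\xi_b)$ is a nowhere vanishing section of $\omega^6$ on the scheme of bases. It is independent of the Weierstrass equation and alternating in the three points. This proves (2).

An invariant generator of $\omega^6$ for $G_{24}$ would give, after reduction and division by $v_1^6$, an invariant of $\F_4((z^{-1}))$ of valuation $-6$. By (F1), the invariants have valuation divisible by $12$. So (2) shows that $M$ is nontrivial on $G_{24}$, whereas $\chi$ and $\psi$ are trivial there. Now (3) follows from \eqref{eq:bssw}.
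\end{proof}

\begin{prop}\label{prop:trace}
The class of $M\otimes\omega^6$ in $H^1(\G,A^*)$ lifts to a class $y\in\pi_0(\tau_{\le3}\cL)^{h\G}$.
\end{prop}

\begin{proof}
We must lift $M\otimes\omega^6$ to a module over $\tau_{[0,2]}\cE$; such a lift is locally free of rank one. Since $\omega^6$ comes from a sphere, it suffices to lift $M$.

The sheaf $\tau_{[0,2]}\cE$ is a square-zero extension of $A$. That is, it is the pullback of two sections $d,d_0\colon A\to A\oplus\Sigma^3\omega$, where $d_0$ is the trivial one. For a sheaf of $A$-modules $N$, regard $d^*N$ as an $A$-module through $d_0$. The cofibre sequence $\Sigma^3\omega\otimes N\to d^*N\to N$ has a boundary map
\[
o_N\colon N\to\Sigma^4\omega\otimes N,
\]
which is a natural transformation of exact functors. A nullhomotopy of $o_N$ is the same as an equivalence $d_0^*N\simeq d^*N$ over $N$. So a connective $N$ lifts if and only if $o_N$ is null \cite[Theorem 16.2.0.2]{SAG}.

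As $A$ is regular, finitely generated Morava modules are dualizable in the derived category of sheaves. For these, $o_N$ has a trace in $H^4(\G,\omega)$. Traces are additive for endomorphisms of cofibre sequences \cite{GPS}, so we obtain a homomorphism $K_0\to H^4(\G,\omega)$.

For $F=1$, $C_2$ and $A_4$, the free module $E^0BF$ lifts to $\tau_{[0,2]}(\cE^{BF})$. By Proposition~\ref{prop:M}(1), the trace of $o_M$ is therefore zero. Since $M$ is invertible, $o_M$ itself is null.
\end{proof}

We next pass to the quotient $\bar\G$. Regard $\cE^{hC_2}$ as a sheaf on profinite $\bar\G$-sets, and put
\[
\cL'=\Sigma\gl_1(\cE^{hC_2})=\tau_{\ge1}(\cL^{hC_2}).
\]
By (F2), its homotopy sheaves in degrees $1$, $2$ and $3$ are $A^*$, $\omega/2$ and $\omega^2/2$.

\begin{lem}\label{lem:descend}
We have $\tau_{\le2}\cL'\simeq\tau_{\ge1}\bigl((\tau_{\le3}\cL)^{hC_2}\bigr)$, and $y$ comes from a class $y'\in\pi_0(\tau_{\le2}\cL')^{h\bar\G}$.
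\end{lem}

\begin{proof}
We have $H^0(C_2,\omega)=H^2(C_2,\omega)=0$. By (F2), the differential $A^*\to H^3(C_2,\omega)$ is zero. The first claim follows from this and (F2). It also follows that $H^3(C_2,\omega)$ injects into $\pi_0(\tau_{\le3}\cL)^{hC_2}$.

For the second claim, we must show that $y$ restricts to zero on $C_2$. By Proposition~\ref{prop:M}(2), the restriction of $y$ to $G_{48}$ comes from a class $c\in H^3(G_{48},\omega)$. The restriction of $c$ to $C_2$ is $\G$-invariant, because that of $y$ is. So it lies in $\F_2v_1$ by Lemma~\ref{lem:inv}, and it is zero by Lemma~\ref{lem:finite}(3).
\end{proof}

\subsection{An arithmetic subgroup}
Let $\Gamma=\OO[1/10]^*/(-2)^{\Z}\subset\G$, with the discrete topology. Fix an isomorphism $\OO\otimes\Z_5\cong M_2(\Z_5)$. Let $\cT$ be the complex whose simplices are the chains of lattices $L_0\subsetneq\dots\subsetneq L_k\subseteq5^{-1}L_0$ in $\Q_5^2$. It triangulates the product of the Bruhat--Tits tree with a line, so it is contractible of dimension two; see \cite{Beh}. The group $\bar\Gamma$ acts on it.

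Since $\OO$ has class number one, there is one orbit of vertices, with stabilizer $\bar G_{48}$. This stabilizer acts transitively on $\PP^1(\F_5)$, with isotropy group $\bar C_8$. So there are two orbits of edges: those of index $5$, with stabilizer $\bar C_8$, and the edges $L\subset5^{-1}L$, with stabilizer $\bar G_{48}$. There is one orbit of triangles, with stabilizer $\bar C_8$.

For a sheaf $\cF$ on profinite $\bar\G$-sets, let $\cF^{h\bar\Gamma}$ denote the ordinary homotopy fixed points of the spectrum $\cF(\bar\G)$. Taking the fibre of the restriction $\cF^{h\bar\G}\to\cF^{h\bar\Gamma}$ defines relative cohomology groups $H^*(\bar\G,\bar\Gamma;-)$.

\begin{prop}\label{prop:Gamma}
The restriction of $y'$ to $\bar\Gamma$ lifts to a class in $\pi_0(\cL')^{h\bar\Gamma}$ which vanishes on $\bar G_{48}$.
\end{prop}

\begin{proof}
We compute homotopy fixed points using the skeleta of $\cT$, and lift over one orbit of cells at a time.

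On the vertex, $y'$ has trivial image in $H^1(\bar G_{48},A^*)$ by Proposition~\ref{prop:M}(2). Also $H^2(\bar G_{48},\omega/2)=0$ by Lemma~\ref{lem:finite}(1). So $y'$ is null there. Choose a nullhomotopy, and lift by the base point.

An edge with stabilizer $F$ now determines an element of $\pi_1(\tau_{\le2}\cL')^{hF}$. Since $H^1(F,\omega/2)=0$, this group embeds in $(A^*)^F$. For $F=\bar C_8$, every such unit lifts to $\pi_1(\cL')^{hF}=(\pi_0E^{hC_8})^*$ by (F3). For $F=\bar G_{48}$, the unit is the scalar by which the central element $5^{\pm1}$ acts on $M\otimes\omega^6$. It lies in $(A^*)^{\G}=\Z_2^*$, so it lifts as well.

The obstruction on the triangle lies in $\pi_1$ of the fibre of
\[
(\cL')^{h\bar C_8}\to(\tau_{\le2}\cL')^{h\bar C_8}.
\]
This map is injective on $\pi_1$ by (F3). On $\pi_2$ its target is $(\omega/2)^{\bar C_8}$. By Lemma~\ref{lem:finite}(2), every element of that group is the image of a transfer. So the obstruction group is zero.
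\end{proof}

To compare $\bar\Gamma$ with $\bar\G$, we use Henn's approximation theorem \cite{Hen96,Hen98}. Let $H$ be a compact $2$-adic analytic group, or a virtually torsion-free discrete group acting cocompactly with finite stabilizers on a contractible complex. The theorem says that
\begin{equation}\label{eq:henn}
H^*(H,\F_2)\to\lim_{F}H^*(C_H(F),\F_2)
\end{equation}
has finite kernel and cokernel. Here $C_H(F)$ is the centralizer, and the limit is over the Quillen category of nontrivial elementary abelian $2$-subgroups of $H$.

\begin{prop}\label{prop:relative}
Let $N$ be a finitely generated $A$-module with a continuous semilinear $\bar\G$-action. Then $H^s(\bar\G,\bar\Gamma;N)=0$ for $s\ge5$. Moreover, $H^4(\bar\G,\bar\Gamma;\omega^2/2)=0$.
\end{prop}

\begin{proof}
Put $\Gamma_0=\bar\Gamma\cap\bar G=\OO[1/5]^*/\{\pm1\}$ and $\Gamma_1=\bar\Gamma\cap\bar S$. Cohomology with finite coefficients is finite in each degree, so it commutes with the limit $N=\lim N/\m^kN$. By this and Galois descent, it is enough to study $H^s(\bar G,\Gamma_0;N)$ for finite $2$-primary $\bar G$-modules $N$.

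\emph{Step 1: elementary abelian subgroups.} A nontrivial elementary abelian $2$-subgroup of $\bar G$ is the image of a copy of $C_4$ or $Q_8$. By the Skolem--Noether theorem, the copies of each are conjugate in $D^*$. The uniformizer $1+i$ normalizes the standard copies, so they are conjugate in $G$. The normalizer of $Q_8$ in $G$ is $\Z_2^*G_{24}$. In $\Gamma_0$, a finite subgroup fixes a lattice, so it is conjugate into $\bar G_{24}$.

Thus each of $\bar G$ and $\Gamma_0$ has one class of involutions and one class of four-groups, and induces the automorphism group $C_3$ on a four-group. The centralizers are as follows:
\[
\begin{array}{c|c|c}
&\text{in }\Gamma_0&\text{in }\bar G\\ \hline
\bar C_4&\langle-1+2i,\,-1-2i\rangle\rtimes\bar Q_8&(1+(1+i)^3\Z_2[i])\rtimes\bar Q_8\\
\bar Q_8&5^{\Z}\times\bar Q_8&(1+4\Z_2)\times\bar Q_8.
\end{array}
\]
All of them lie in $\bar S$. It follows that the Quillen categories of $\bar S$ and $\Gamma_1$ are both equivalent to the poset of nontrivial subgroups of $\bar Q_8$.

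Write $U^k=1+(1+i)^k\Z_2[i]$. Then $U^3\cong\Z_2^2$, and its subgroup of squares is $U^5$. The elements $-1\pm2i$ lie in $U^3\setminus U^4$, and their product $5$ lies in $U^4\setminus U^5$. So they form a basis of $U^3$. Hence both inclusions of centralizers have the form $\Z^k\rtimes\bar Q_8\to\Z_2^k\rtimes\bar Q_8$, and they induce isomorphisms on cohomology with coefficients in $\F_2$.

By \eqref{eq:henn}, $H^s(\bar S,\Gamma_1;\F_2)=0$ for large $s$. The group $\bar S$ is pro-$2$, and both $\bar S\subset\bar G$ and $\Gamma_1\subset\Gamma_0$ have index three. So $H^s(\bar G,\Gamma_0;N)=0$ for large $s$, uniformly in $N$.

\emph{Step 2: descending induction.} Choose an open normal uniform subgroup $U\subset\bar G$. It is a Poincar\'e duality group of dimension four \cite{Laz}. The group $\Gamma_0\cap U$ acts freely on $\cT$, so its cohomological dimension is at most two. Shapiro's lemma gives
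\[
H^s(\bar G,\Gamma_0;\Z[\bar G/U]\otimes N)=H^s(U,N)\qquad(s\ge4).
\]
Suppose that $s\ge4$ and that relative cohomology vanishes in degree $s+1$ for all $N$. Then the augmentation induces a surjection
\[
H^s(U,N)_{\bar G/U}\to H^s(\bar G,\Gamma_0;N).
\]
By descending induction, the target vanishes for $s\ge5$. For $s=4$ and $2N=0$, the source is $N_G$ by duality. Lemma~\ref{lem:inv} now gives the last claim.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:X}}
Consider the map
\[
(\cL')^{h\bar\G}\longrightarrow(\tau_{\le2}\cL')^{h\bar\G}\times_{(\tau_{\le2}\cL')^{h\bar\Gamma}}(\cL')^{h\bar\Gamma}.
\]
Its fibre is the spectrum of relative sections of $\tau_{\ge3}\cL'$. The groups contributing to $\pi_{-1}$ of the fibre are
\[
H^{t+1}(\bar\G,\bar\Gamma;\pi_t\cL'),\qquad t\ge3.
\]
They all vanish, by (F2) and Proposition~\ref{prop:relative}. That proposition also shows that the tower of relative sections of the Postnikov truncations stabilizes in each degree, so there is no $\lim^1$ term. The map is therefore surjective on $\pi_0$.

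Lemma~\ref{lem:descend} and Proposition~\ref{prop:Gamma} give a point of the target. Lift it, and let $Y$ be the image of the lift in $\pi_0\cL^{h\G}$. Then $\varepsilon(Y)=M\otimes\omega^6$, and $Y$ becomes trivial in $\Pic(E^{hG_{48}})$. The class $X=\Sigma^{12}Y$ has Morava module $M$. By Proposition~\ref{prop:M}(3), it has the required properties. \qed

\section{Exotic elements at odd primes}

We now assume $2\le n\le p-2$ and prove Theorem~\ref{thmC}. The main point is the computation of $H^*(G,V')$. The statements below with trivial coefficients, and the use of the flag variety, are due to Dotto--Le Hung \cite{DL}; for $p\gg n$, the ring $H^*(G,\F)$ was found earlier by Kang--Salch \cite{KS}. We treat both kinds of coefficients together because we need the module structure.

\subsection{A computation on the flag variety}
Let $T\subset B\subset\GL_n$ be the diagonal and upper triangular subgroups over $\F$. Let $\ft$ and $\fb$ be their Lie algebras, and let $\fn\subset\fb$ consist of the strictly upper triangular matrices.

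Since $n<p-1$, the valuation of $D$ makes $S$ a $p$-valued group. Its graded Lie algebra is a module over $\F_p[\pi]$, where $\pi$ is induced by the $p$th power map. The matrix description in \S\ref{ssec:first} gives $\gr S\otimes\F=\fn\oplus\pi\,\mathfrak{gl}_n[\pi]$. Hence
\[
\fg:=(\gr S/\pi)\otimes\F=\fn\ltimes(\mathfrak{gl}_n/\fn),
\]
where the second factor is abelian. On $\gr V'=V(-\lambda_1)$, the first factor acts in the standard way and the second acts by zero. We also write $\lambda_j$ for the $j$th diagonal character of $T$.

\begin{lem}\label{lem:lie}
We have $H^*(\fg,\F)^{\F^*}=\Lambda(x_1,x_3,\dots,x_{2n-1})$, with $|x_k|=k$. The module $H^*(\fg,\gr V')^{\F^*}$ is free over $\Lambda(x_1,\dots,x_{2n-3})$ on $v_1$ and one class of degree one.
\end{lem}

\begin{proof}
Let $N$ be $\F$ or $V(-\lambda_1)$. Every $T$-weight $\mu=\sum a_j\lambda_j$ of $\Lambda^*\fg^*\otimes N$ satisfies $|a_j|\le n\le p-2$. Suppose that $\mu$ is trivial on $\F^*$, and take $0\le j<n$. Then $\sum a_jp^j$ is a multiple of $p^n-1$ of smaller absolute value, so it is zero. This forces all $a_j=0$. Thus invariants for $\F^*$ and for $T$ agree. The trace form identifies $(\mathfrak{gl}_n/\fn)^*$ with $\fb$, and so
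\[
H^s(\fg,N)^{\F^*}=\bigoplus_{a+b=s}H^a(\fn,\Lambda^b\fb\otimes N)^T=\bigoplus_{a+b=s}H^a(B,\Lambda^b\fb\otimes N).
\]

To justify the second equality, filter the cochains of the unipotent radical of $B$ by powers of the augmentation ideal \cite[I.9]{Jan}. The first page is the tensor product of the coefficients with $\Lambda^*\fn^*$ and with exterior and symmetric algebras on the positive Frobenius twists of $\fn^*$. A term involving a twist has weight $\mu-p\nu$, where $\mu$ is as above and $\nu$ is a nonzero sum of positive roots. Such a weight is nonzero. So only the Lie algebra complex contributes in weight zero.

Let $\Fl=\GL_n/B$. The $B$-module $\fn$ defines the bundle $\Omega^1_{\Fl}$. The character $-\lambda_1$ defines the pullback of $\OO(1)$ along the projection $f\colon\Fl\to\PP^{n-1}$. The $B$-cohomology of a module is the $\GL_n$-cohomology of the derived sections of its bundle.

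The Hodge cohomology of $\Fl$ is $\F[t_1,\dots,t_n]/(c_1,\dots,c_n)$, with trivial action. Here $t_j\in H^1(\Omega^1)$ is the Chern class of $\lambda_j$, and the $c_k$ are the elementary symmetric functions. Both $H^*(\GL_n,\F)$ and $H^*(\GL_n,V^*\otimes V)$ equal $\F$, in degree zero \cite[II.4.13]{Jan}. Hence
\begin{equation}\label{eq:flag1}
H^*(B,\Lambda^*\fn)=\F[t_1,\dots,t_n]/(c_1,\dots,c_n).
\end{equation}

For the twisted coefficients, filter $\Omega^b_{\Fl}(1)$ with quotients $f^*\Omega^c_{\PP^{n-1}}(1)\otimes\Omega_f^{b-c}$. The direct images of $\Omega_f^*$ are trivial bundles, given by the Hodge cohomology of the fibre $\Fl'$. By Bott's formula, valid in every characteristic, $\Omega^c_{\PP^{n-1}}(1)$ is acyclic for $c>0$. So $H^*(\Fl,\Omega^*(1))=V^*\otimes H^*(\Fl',\Omega^*)$. As a module over \eqref{eq:flag1}, we obtain
\begin{equation}\label{eq:flag2}
H^*(B,\Lambda^*\fn\otimes V(-\lambda_1))=\F[t_1,\dots,t_n]/(t_1,c_1,\dots,c_{n-1})\cdot v_1.
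\end{equation}

Finally, filter $\Lambda^*\fb$ with associated graded $\Lambda^*\fn\otimes\Lambda^*\ft$. The extension $\fn\to\fb\to\ft$ is dual to the Atiyah sequence of the natural $T$-torsor on $\Fl$. Its connecting map therefore sends the standard basis of $\ft$ to the $t_j$, up to sign. So the first differential is the Koszul differential for $t_1,\dots,t_n$.

Both \eqref{eq:flag1} and \eqref{eq:flag2} are concentrated in bidegrees $(a,a)$. Thus each bidegree $(a,b)$ meets only one step of the filtration, and there are no further differentials or extensions. The Koszul homology of a quotient by a homogeneous regular sequence is the exterior algebra on that sequence. The element $c_k$ gives the class $x_{2k-1}$, in bidegree $(k-1,k)$, and $t_1$ gives the extra class of degree one.
\end{proof}

\begin{prop}\label{prop:odd}
The ring $H^*(\G,\Z_p)$ is torsion-free, and
\[
H^*(\G,\Z_p)\otimes\F=H^*(G,\F)=\Lambda(x_1,\dots,x_{2n-1}).
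\]
The module $H^*(G,V')$ is free over $\Lambda(x_1,\dots,x_{2n-3})$ on $v_1$ and $h$.
\end{prop}

\begin{proof}
We use the multiplicative spectral sequence of a $p$-valued group \cite{Laz,Sor}:
\[
H^*(\fg,\gr N)^{\F^*}\Longrightarrow H^*(G,N).
\]
For $N=\F$, the first page has dimension $2^n$. By \cite{Laz}, $H^*(G,\Q_p)$ is the cohomology of the Lie algebra $D$, which also has dimension $2^n$. So the spectral sequence degenerates, and $H^*(G,\Z_p)$ is torsion-free. The Galois group acts through conjugation by elements of $D^*$, hence trivially on this Lie algebra cohomology. Its order is prime to $p$, so $H^*(\G,\Z_p)=H^*(G,\Z_p)$.

Now take $N=V'$. The class $v_1$ is a permanent cycle, and it spans the first page in degree zero. So $x_1v_1$ is nonzero in $H^1(G,V')$. It maps to zero in $H^1(G,E_q/\m)$, whereas $h$ does not. Hence $x_1v_1$ and $h$ are linearly independent.

The first page has dimension two in degree one, so both generators in Lemma~\ref{lem:lie} are permanent cycles. The spectral sequence therefore degenerates. Its abutment is free on $v_1$ and a class of degree one, and we may take that class to be $h$.
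\end{proof}

\subsection{Proof of Theorem~\ref{thmC}}
After clearing denominators, the Chern character maps each Postnikov truncation of $\tau_{\ge q}ku$ to a product of Eilenberg--Mac\,Lane spectra, injectively on homotopy groups. Since $H^*(\G,\Z_p)$ is torsion-free, the induced map of descent spectral sequences is injective. So the spectral sequence for $\cK^{h\G}$ degenerates. It converges because $H^*(\G,\Z_p)$ is bounded. Every class in $H^q(\G,\Z_p)$ is thus a leading term, and Lemma~\ref{lem:J} gives
\[
\alpha_1\cdot H^q(\G,\Z_p)\subseteq\phi(\kappa_{n,p}).
\]

By Proposition~\ref{prop:odd}, the image of the left side in $H^{q+1}(G,V')$ spans $h\cdot H^q(G,\F)$. The dimension of this space is at least the number of monomials of degree $q$ in $\Lambda(x_1,\dots,x_{2n-3})$, and that number is $r$. Hence $\phi(\kappa_{n,p})$ is an $\F_p$-vector space of dimension at least $r$.

It remains to see that $r>0$ when $q\le(n-1)^2$. By induction on $m\ge2$, the sums of subsets of $\{1,3,\dots,2m-1\}$ are exactly the integers between $0$ and $m^2$ other than $2$ and $m^2-2$. Take $m=n-1$. We have $q\ne2$ because $p$ is odd, and $q\ne m^2-2$ because $2p$ is not a square. \qed

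\end{document}
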